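\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand\CC{\mathbb C}\newcommand\RR{\mathbb R}\newcommand\ZZ{\mathbb Z}\newcommand\LL{\mathbb L}
\newcommand\cA{\mathcal A}\newcommand\cB{\mathcal B}\newcommand\cC{\mathcal C}\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}\newcommand\cK{\mathcal K}\newcommand\cO{\mathcal O}\newcommand\cW{\mathcal W}
\newcommand\ii{\mathrm i}\newcommand\one{\mathbf 1}\newcommand\bz{\mathbf z}\newcommand\core{\mathfrak c}
\newcommand\sfG{\mathsf G}\newcommand\op{\mathrm{op}}\newcommand\pr{\mathrm{pr}}
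\DeclareMathOperator\MF{MF}\DeclareMathOperator\Hom{Hom}\DeclareMathOperator\Coh{Coh}
\DeclareMathOperator\MS{SS}\DeclareMathOperator\ms{ss}\DeclareMathOperator\diag{diag}
\DeclareMathOperator\coker{coker}\DeclareMathOperator\re{Re}\DeclareMathOperator\im{Im}

\begin{document}

\title{Berglund--H\"ubsch Milnor fibers and the rotation of a line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of homological mirror symmetry for the Milnor fiber of an invertible polynomial. The statement was conjectured by Lekili and Ueda, and Gammage derived its 2-periodic form from a conjecture on deformations of Fukaya categories. Our argument is unconditional and $\ZZ$-graded. The torus action on $\CC^n$ reduces it to one calculation, about a line rotating in the plane.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We start from an $n\times n$ matrix $A=(a_{ij})$ of nonnegative integers with nonzero determinant. Its rows and columns define a Berglund--H\"ubsch pair \cite{BH} of invertible polynomials,
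\[
W=\sum_i\prod_j x_j^{a_{ij}},\qquad W^\vee=\sum_j\prod_i z_i^{a_{ij}}.
\]
We do not ask that the singularities be isolated or the weights positive. The Milnor fiber $V=W^{-1}(1)$ carries the Liouville structure induced from $\CC^n$. Every other nonzero fiber is obtained from it by rescaling the coordinates.

Let $\sfG_A$ be the abelian group generated by $e_1,\dots,e_n,\delta$ with relations $\sum_i a_{ij}e_i=\delta$ for all $j$. Set $\deg z_i=e_i$ and $\deg z_0=\delta-\sum_i e_i$. The diagonal groups $\Gamma^\vee\supset G^\vee$ dual to $\sfG_A$ and $\sfG_A/\delta$ then act on $\CC^{n+1}$, and on $\partial\CC^n=\{z_1\cdots z_n=0\}$.

\begin{theorem}\label{thm:main}
There are equivalences of $\ZZ$-graded dg categories
\[
\cW(V)\cong\MF^{\Gamma^\vee}(\CC^{n+1},z_0z_1\cdots z_n+W^\vee)\cong\MF^{\Gamma^\vee}(\partial\CC^n,W^\vee).
\]
The same holds for the 2-periodic wrapped Fukaya category, with $G^\vee$ in place of $\Gamma^\vee$.
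\end{theorem}

The last category consists of factorizations with coherent components. It is the deformation of $\Coh(\partial\CC^n)$ by $W^\vee$.

\subsubsection*{Comparing with \cite{Gam}}
The graded statement is the conjecture of Lekili and Ueda \cite{LU1}. It is known for simple singularities \cite{LU2}, and the case of curves is treated in \cite{Hab,CCJ}. The 2-periodic statement is the main theorem of Gammage \cite{Gam}, whose argument is the only one we know for general $A$. He cuts $V$ into sectors along a degenerate fibration and matches the pieces with a blowup of the mirror. This uses mirror symmetry for very affine hypersurfaces \cite{GS}, Nadler's calculation for $x_1\cdots x_n$ \cite{Nad}, and a conjecture describing the effect of filling in the central fiber.

None of these ingredients appears below. We glue no categories and deform none. From Floer theory we take only the general theorems of Ganatra, Pardon and Shende recalled in \S\ref{sec:stops}.

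\begin{remark}
The conjecture used in \cite{Gam} seems to need a hypothesis on the central fiber. For the model $(\CC,x^2)$ the monodromy exchanges the two points of the fiber, so the proposed deformation class is zero. Yet $\cW(\CC,x^2)$ is proper and $\cW(\CC^\times,x^2)$ is not. This is one reason to want an unconditional proof.
\end{remark}

\subsubsection*{The basic calculation}
Sheaves on the space $\RR^n$ of angles act, by rotation, on conic microlocal sheaves on $\CC^n$. The Lagrangian plane $\RR^n\subset\CC^n$ generates under this action, and its endomorphism algebra is a product of $n$ copies of the algebra for a line in $\CC$. We identify the latter with the endomorphisms of the factorization $w\cdot w$ of $w^2$. The dual potential therefore first appears as $\sum_j w_j^2$. When the exponents of $W$ are even, its Fukaya--Seidel category is obtained by the base change $w_j=\prod_i z_i^{a_{ij}/2}$.

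\subsubsection*{Removing stops}
We show in \S\ref{sec:skel} that the skeleton of $V$ is an explicit Legendrian in $S^{2n-1}$. For large even $k$, the Legendrian of the matrix $kA$ contains two parallel copies of the Legendrian of $A$. Removing the rest of this stop is a Serre quotient on the mirror. The category $\cW(V)$ is the kernel of forgetting one of the two copies, and Kn\"orrer periodicity identifies this kernel.

Several of the ideas have earlier sources. Nadler \cite{Nad} computes sheaves on Lagrangian cones in $\CC^n$ monadically. The rotation was quantized by Chiu \cite{Chiu}, following Tamarkin \cite{Tam}. The link between rotating a disk and factorizing $v^k$ is found in \cite{DK,Lur2}, and the principle that a torus action fibers the mirror over the dual torus is Teleman's \cite{Tel}. Our skeleton is the image in $\CC^n$ of that of \cite{FLTZ,GS,Zhou}, and we reach it by a variant of the tailoring of \cite{Mik,Ab}. Skeleta meeting the coordinate hyperplanes are also studied microlocally in \cite{HS}.

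\subsubsection*{Conventions}
Categories are $\CC$-linear and stable, small ones are idempotent complete, and sheaves are unbounded complexes. We write $\one=(1,\dots,1)$ and $\ii=\sqrt{-1}$. Everything is $\ZZ$-graded until Appendix \ref{sec:app}.

\section{Symplectic and algebraic background}

This section fixes notation and collects the general facts that we use.

\subsection{Stops and doubling}\label{sec:stops}
Put $\mu_j=|x_j|^2/2$ and $\theta_j=\arg x_j$. Give $\CC^n$ the Liouville form $\sum_j\mu_j\,d\theta_j$, with Liouville field $Z$.

\begin{theorem}[{\cite[Theorem 1.4]{GPS3}}]\label{thm:gps}
Let $L\subset\CC^n$ be a closed subanalytic Lagrangian cone with link $\Lambda$. Then $\cW(\CC^n,\Lambda)^\op$ is equivalent to the category of compact objects in $\mu sh_L(L)$. Linking disks correspond to corepresentatives of microstalks.
\end{theorem}

\begin{theorem}[\cite{GPS2}]\label{thm:double}
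Let $Y\subset S^{2n-1}$ be a Liouville hypersurface which is Weinstein up to deformation, and let $Y^+$ be a small positive pushoff. Suppose their cores $\Lambda,\Lambda^+$ are subanalytic Legendrians. Then $\cW(Y)$ is equivalent to the subcategory of $\cW(\CC^n,\Lambda\sqcup\Lambda^+)$ generated by the linking disks of $\Lambda$.
\end{theorem}

Indeed, a hypersurface and its core define the same stopped category, and the cup functor $\cW(Y)\to\cW(\CC^n,Y\sqcup Y^+)$ is fully faithful by \cite[Example 10.7]{GPS2}. By stop removal, the linking disks of $\Lambda$ generate the kernel of forgetting $Y$. If $Y$ is Weinstein, this kernel is the image of the cup functor, since cocores generate and are sent to linking disks. Kernel and image are both invariant under deformations of $Y$, which can be realized by isotopies of hypersurfaces after shrinking by the Liouville flow.

\subsection{Conic sheaves}
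Write $x=q+\ii p$. Let $\cC$ be the category of sheaves $F$ on $\RR^n_q\times\RR_h$ which are conic for the scaling $(q,h)\mapsto(\epsilon q,\epsilon^2h)$ and lie in Tamarkin's category. The second condition means that $F*\CC_{[0,\infty)}\to F$ is an isomorphism, where we convolve along $h$.

Let $\ms(F)\subset\CC^n$ be the set of $x$ such that $dh-p\,dq$ lies in $\MS(F)$ over some point $(q,h)$. Since $F$ is conic, necessarily $h=q\cdot p/2$. On this hypersurface $dh-p\,dq$ restricts to our Liouville form. An object with empty $\ms$ is zero. For a closed cone $L$, let $\cC_L$ consist of the $F$ with $\ms(F)\subset L$.

\begin{lemma}\label{lem:dense}
The set $\ms(F)$ is the closure of its intersection with $(\CC^\times)^n$.
\end{lemma}
\begin{proof}
Otherwise, near some point it is nonempty and contained in a hyperplane $q_j=p_j=0$. This contradicts involutivity \cite[Theorem 6.5.4]{KS}.
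\end{proof}

\begin{lemma}\label{lem:mush}
If $L$ is a closed subanalytic Lagrangian cone with $L\cap\ii\RR^n=0$, then microlocalization is an equivalence $\cC_L\cong\mu sh_L(L)$.
\end{lemma}
\begin{proof}
We have $|p|\le C|q|$ on $L$. So on the region $h<-C|q|^2$, an object $F\in\cC_L$ is constant along vertical lines, and hence zero. Let $\tau$ be the coordinate dual to $h$. Near a nonzero covector with $\tau=0$, the set $\MS(F)$ lies in $\{\tau=0\}$. By involutivity, such a covector in $\MS(F)$ would propagate down into the region where $F=0$, so there is none.

Thus Tamarkin's projector identifies $\cC_L$ with the sheaves microsupported on the Legendrian lift of $L$, modulo constant sheaves. By scaling, this category and $\mu sh_L(L)$ both equal their germs at the origin. The Legendrian has just one point over the origin, so the germs agree by the refined microlocal cutoff \cite[Proposition 5.2.3]{KS}; compare \cite{Nad}.
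\end{proof}

\subsection{Toric Lagrangians}\label{sec:toric}
Let $M$ be any matrix of the same kind as $A$. Define canonical coordinates on $T^*\RR^n_\theta$ by $\psi=M\theta$ and $\mu=M^Tt$, and set
\[
\LL_M=\{t_i\ge0\text{ for all }i,\ \ \psi_i\in2\pi\ZZ\text{ if }t_i>0\}.
\]
Let $\kappa(\theta,\mu)=(\sqrt{2\mu_j}\,e^{\ii\theta_j})_j$, defined for $\mu\ge0$. The image $L_M=\kappa(\LL_M)$ is a semialgebraic Lagrangian cone, with link $\Lambda_M$. We write $\cC_M$ for $\cC_{L_M}$. A number used as a subscript denotes a scalar matrix; thus $L_2=\RR^n$.

If $t\ge0$ and $t_i>0$, then $\mu_j\ge t_i>0$ whenever $M_{ij}>0$. So $\psi_i$ is defined modulo $2\pi$ near the corresponding point of $\CC^n$, and $\kappa^{-1}(L_M)=\LL_M$.

For $I\subset\{1,\dots,n\}$ and $m\in\ZZ^n$, let $\LL_{I,m}\subset\LL_M$ be the stratum
\[
t_i>0,\ \psi_i=2\pi m_i\quad(i\in I),\qquad t_i=0,\ 2\pi m_i<\psi_i<2\pi(m_i+1)\quad(i\notin I).
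\]
Call $I$ \emph{full} if each column of $M$ has a nonzero entry in some row $i\in I$. The strata with $I$ full are those lying in $\{\mu>0\}$, the locus where all $\mu_j$ are positive.

Let $\cA$ be the category of sheaves on $\RR^n_\theta$ with the convolution product. Let $\cA_M$ be the subcategory of sheaves microsupported on $\LL_M$. Write $\cO_m$ for the dualizing sheaf of the open cone $\{\psi_i<2\pi m_i\}$, extended by zero. The following facts are products of evident statements on the line; see \cite{FLTZ}.

\begin{itemize}
\item The $\cO_m$ corepresent the stalks on the open cells, up to shift, and $\cO_m*\cO_{m'}=\cO_{m+m'}$. Sending $S(m)$ to $\cO_m$ identifies the derived category of $\ZZ^n$-graded modules over $S=\CC[u_1,\dots,u_n]$ with $\cA_M$, as symmetric monoidal categories.
\item The sheaf $\cO_0$ is an idempotent algebra in $\cA$, and $\cO_0*-$ fixes $\cA_M$.
\item The module $N_{I,m}=(S/(u_i)_{i\in I})(m+\one)$ corepresents the microstalk along $\LL_{I,m}$, up to shift.
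\item If an integer $k$ divides $M$, then $\cO_0*-:\cA_k\to\cA_M$ is extension of scalars. It sends the $j$th variable to $\prod_iu_i^{M_{ij}/k}$.
\end{itemize}
We call the variables $w_j$ for the matrix $2$, and $v_j$ for a larger scalar matrix $k$.

\subsection{Factorizations}
Grade $S$ by $\sfG_M$, and put $y_j=\prod_iu_i^{M_{ij}}$ and $W_M^\vee=\sum_jy_j$. Let $D(S,W^\vee_M)$ be the coderived category of graded factorizations, in which the twist by $\delta$ is the shift $[2]$. We use the same notation for other rings.

We need three facts from \cite{Pos}.
\begin{itemize}
\item Over a Noetherian ring, finitely generated factorizations are compact generators. They span the absolute derived category $\MF$.
\item Over a polynomial ring, $D$ is the homotopy category of factorizations with free components.
\item The direct-sum totalization of a bounded below exact sequence is zero in $D$.
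\end{itemize}

When $M=kA$, the quotient of $\sfG_M$ by $\delta$ and the $ke_i$ is $(\ZZ/k)^n$. We call the image of a degree in this group its \emph{class}.

\begin{lemma}\label{lem:gen}
Every finitely generated factorization $E$ of $W_M^\vee$ lies in the thick subcategory generated by the $N_{I,m}$ with $I$ full. If $M=kA$ and $E$ vanishes in certain classes, we need only the $N_{I,m}$ which vanish in those classes.
\end{lemma}
\begin{proof}
Take $I$ maximal such that the subfactorization killed by $u_I=(u_i)_{i\in I}$ is nonzero. It splits according to the $I$-coordinates of the class. The other variables act injectively on it, so a nonzero summand occupies every class with its $I$-coordinates. By Noetherian induction we may assume that $E$ is a factorization over $S/(u_I)$ with fixed $I$-coordinates. Resolving, we may take its components free over $S/(u_I)$. We now use descending induction on $I$.

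If $I$ is full, the potential vanishes on $S/(u_I)$. Then $E$ is an extension of the kernel and image of its differential, and these have finite free resolutions.

Otherwise some $y_j$ involves no variable in $u_I$. Since $M$ is invertible, $y_j$ is a linear combination of the $u_i\partial_iW^\vee_M$. Those with $i\in I$ act on $E$ by zero. The others are nullhomotopic, as one sees by differentiating the identity $d^2=W^\vee_M$. So $E$ is a summand of $E/y_jE$, which is filtered by twists of the $E/u_iE$ with $i\notin I$.
\end{proof}

Consider the weight-graded dg algebra over $\CC[w]$
\[
\cE=\CC[w]\langle\alpha,\beta\rangle/(\alpha^2,\beta^2)\,[(\alpha\beta+\beta\alpha)^{-1}],\qquad d\alpha=d\beta=w.
\]
Here $w,\alpha,\beta$ have weight $1$, and $\alpha,\beta$ have degree $-1$. It is the algebra $\bigoplus_m\Hom(K,K(m))$ for the rank one factorization $K=(w,w)$ of $w^2$, with $\alpha,\beta$ the off-diagonal matrix units.

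\begin{corollary}\label{cor:alg}
Suppose all entries of $M$ are even, and put $w_j=\prod_iu_i^{M_{ij}/2}$. Then $D(S,W^\vee_M)$ is the category of $\ZZ^n$-graded modules over $S\otimes_{\CC[w_1,\dots,w_n]}\cE^{\otimes n}$.
\end{corollary}
\begin{proof}
This algebra is $\bigoplus_{m\in\ZZ^n}\Hom(K,K(m))$ for $K=\bigotimes_j(w_j,w_j)$. If $I$ is full, every $w_j$ kills $N_{I,m}$. So $N_{I,m}$ is a summand of $N_{I,m}\otimes K$, which is a finite complex of twists of $K$. By Lemma \ref{lem:gen} these twists generate.
\end{proof}

\section{The skeleton of the Milnor fiber}\label{sec:skel}

In this section $t$ and $\psi$ are the coordinates attached to $A$. Our goal is the following.

\begin{proposition}\label{prop:skel}
Up to Liouville deformation, $V$ is the completion of a Liouville hypersurface $Y\subset S^{2n-1}$ with core $\Lambda_A$. Along the core, the rotation $\sum_i\partial_{\psi_i}$ crosses $Y$ transversely, in the same direction as the Reeb flow.
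\end{proposition}

\subsection{Tailoring}
We cut off the monomials of $W$ by increasing functions of the action coordinates. Monotonicity will keep the fiber symplectic with no estimate.

Choose a smooth nondecreasing function $f$ on $(0,\infty)$, equal to $\sqrt{2\mu}$ near $0$ and to $1$ on $[1,\infty)$. Choose a smooth function $\chi$ which vanishes on $(-\infty,0]$ and has positive derivative on $(0,\infty)$. We require $\chi(t)=e^{-1/\sqrt t}$ for small $t>0$ and $\chi(t)=t$ for $t\ge1$. Put
\begin{align*}
f_s&=(1-s)\sqrt{2\mu}+sf,&\chi_s&=1-s+s\chi&&(0\le s\le1),\\
f_s&=f,&\chi_s(t)&=\chi(t+1-s)&&(1\le s\le2).
\end{align*}
Define smooth functions on $\CC^n$ by
\[
g_i=\chi_s(t_i)\prod_j\bigl(f_s(\mu_j)e^{\ii\theta_j}\bigr)^{a_{ij}},\qquad W_s=\sum_ig_i,
\]
and let $V_s=W_s^{-1}(1)$. Thus $V_0=V$.

We compute on $(\CC^\times)^n$ and extend our formulas by continuity. The matrix
\[
H=\frac{\partial\log|g|}{\partial t}=\diag\bigl((\log\chi_s)'(t_i)\bigr)+A\diag\bigl((\log f_s)'(\mu_j)\bigr)A^T
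\]
is symmetric and nonnegative. (Where $\chi_s$ vanishes, read $(\log\chi_s)'$ as $0$.) For $s<1$ it is locally bounded below by a positive constant. For $s\ge1$ its first summand is positive in each index with $g_i\ne0$. In either case $Q=g^TH\bar g$ is positive where $W_s\neq0$.

For $c\in\CC$, the Hamiltonian field $X_c$ of $\im(cW_s)$ is given by $X_ct=\re(cg)$ and $X_c\psi=-H\im(cg)$. Hence $X_cW_s=\bar cQ$. It follows that $V_s$ is a smooth symplectic submanifold, whose symplectic normal plane consists of the $X_c$. Its Liouville field is $Z_s=Z-X_c$, where
\begin{equation}\label{eq:flow}
\bar c=\frac{ZW_s}{Q}=\frac{g^THt}{Q},\qquad Z_st=t-\re(cg),\qquad Z_s\psi=H\im(cg).
\end{equation}
Let $\core_s\subset V_s$ be the set of points whose forward orbit is bounded.

\begin{lemma}\label{lem:bounded}
The sets $\core_s$ lie in a common ball. For $s\ge1$ they lie in $\{t\ge0\}$.
\end{lemma}
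\begin{proof}
Put $|t|=\sum_i|t_i|$. Since $\mu=A^Tt\ge0$, both $\max_j\mu_j$ and $\max_it_i$ are comparable to $|t|$.

Suppose first that $s<1$, and consider
\[
\phi_s=\sum_j\int_0^{\mu_j}\tau\,d\log f_s(\tau)+\sum_i\int_0^{t_i}\tau\,d\log\chi_s(\tau).
\]
Every term is nonnegative. These functions are uniformly bounded on bounded sets, because $(\log\chi_s)'\le(\log\chi)'$ and $\tau(\log\chi)'$ is integrable at $0$. They are uniformly proper: for $\tau\ge1$, the first integrand is at least $\frac14$ if $s\le\frac12$, and the second is at least $\frac12$ if $s\ge\frac12$.

We have $d\phi_s=t^TH\,dt$ and $\bar g^TH(t-cg)=0$. Therefore
\[
Z_s\phi_s=\overline{(t-cg)}^{\,T}H(t-cg)\ge0.
\]
So a bounded forward orbit increases $\phi_s$ and accumulates at a point where $t=cg$. It is enough to bound such points.

At such a point $c=\sum_it_i$, and $c\neq0$ because $0\notin V_s$. The definition of $g_i$ gives
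\[
\sum_it_i\log\frac{|t_i|}{|t|}+c\log\frac{|t|}{|c|}=\sum_it_i\log|g_i|=\sum_it_i\log\chi_s(t_i)+\sum_j\mu_j\log f_s(\mu_j),
\]
where terms with zero coefficient are omitted. The left side is at most $(n+1)|t|$. Each term on the right is bounded below independently of $s$. For large $|t|$ one of them is at least a fixed positive multiple of $|t|\log|t|$: take the largest $\mu_j$ if $s\le\frac12$, and the largest $t_i$ if $s\geq\frac12$. This bounds $|t|$.

Now let $s\ge1$. Where $t_i\le0$ we have $g_i=0$ and $Z_st_i=t_i$, so $\core_s\subset\{t\ge0\}$. On this region, if $t_i\ge2$ then $|g_i|=t_i+1-s$. If $t_i\le2$ then $g_i$ and $Zg_i$ are bounded. Thus $ZW_s-W_s$ is bounded, and $|c|Q\le C$ on $V_s\cap\{t\geq 0\}$. When $t_i\ge2$ we also have $Q\ge|g_i|$, and so $Z_st_i\ge t_i-C$. Hence $t_i\le\max(2,C)$ on $\core_s$.
\end{proof}

\subsection{The core}

\begin{lemma}\label{lem:core}
We have $\core_2=V_2\cap L_A$.
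\end{lemma}
\begin{proof}
Work in $\{t\ge0\}$. If $g_i\ne0$ then $t_i>1$, so $f(\mu_j)=1$ and $f'(\mu_j)=0$ whenever $a_{ij}>0$. Thus $g_i=\chi_2(t_i)e^{\ii\psi_i}$, and \eqref{eq:flow} becomes
\[
Q=\sum_i\chi_2'(t_i)\chi_2(t_i),\qquad\bar cQ=\sum_i\chi_2'(t_i)t_ie^{\ii\psi_i},\qquad Z_2\psi_i=\chi_2'(t_i)\im(ce^{\ii\psi_i})\quad(t_i>0).
\]
These equations and $Z_2t=t-\re(cg)$ show that the compact set $V_2\cap L_A$ is invariant. So it lies in $\core_2$.

Conversely, the function $\Sigma=\sum_i\chi_2(t_i)$ satisfies $\Sigma\ge|W_2|=1$ and
\[
Z_2\Sigma\ge\sum_i\chi_2'(t_i)t_i-|c|Q\ge0.
\]
At a maximum of $\Sigma$ on the compact invariant set $\core_2$, both inequalities are equalities. There the $\psi_i$ with $t_i>1$ coincide, so $\Sigma=1$. Hence $\Sigma=1$ on all of $\core_2$, which means that $\psi_i=0$ whenever $t_i>1$. If $0<t_i\le1$, the flow carries $t_i$ past $1$, and $\psi_i$ is constant until it does. So $\psi_i=0$ in this case too.
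\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:skel}]
Take a closed ball larger than that of Lemma \ref{lem:bounded}. Every point of $V_s$ on its boundary leaves the ball in forward time. So $\core_s$ is a repeller \cite[Chapter II]{Con}, and it has a compact neighborhood with smooth boundary along which $Z_s$ points outward \cite{Wil}. This is a Liouville domain with core $\core_s$, and any two such domains have the same completion.

The domain persists for nearby $s'$, and it still contains $\core_{s'}$ because the union of the $\core_s\times\{s\}$ is compact. So the deformation class is independent of $s$. For $s=0$ it is that of $V$.

Along each ray of $L_A$ the function $W_2$ increases from $0$ to $\infty$, with positive derivative where it is nonzero. So radial projection maps $\core_2$ bijectively to $\Lambda_A$ and embeds a neighborhood of $\core_2$ in the sphere. Let $Y$ be the image of a small domain around $\core_2$. Near $\Lambda_A$, use the contact form defined by the section $\{\re W_2=1\}$. Its Reeb field is a positive multiple of $-X_\ii$, which increases $\im W_2$. So does $\sum_i\partial_{\psi_i}$, since it multiplies $W_2$ by $\ii$.
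\end{proof}

\section{Fukaya categories from rotation}

We now compute $\cC_M$ for even $M$, and then locate the subcategories cut out by smaller stops.

\subsection{The action}
For an open box $0\in\Omega\subset\RR^n_\theta$, consider sheaves on $\Omega\times\RR^n_q\times\RR_h$ which satisfy the two conditions defining $\cC$. Define $\ms$ using the covectors $dh-p\,dq-\nu\,d\theta$. Call such a sheaf a \emph{movie} if $\nu=\mu(x)$ on its $\ms$. The next lemma is a form of the construction in \cite{Chiu}.

\begin{lemma}\label{lem:movie}
Restriction to $\theta=0$ is an equivalence from movies to $\cC$. The movie $\widetilde F$ of $F$ satisfies $\ms(\widetilde F|_\theta)=e^{\ii\theta}\ms(F)$, and its formation commutes with external products.
\end{lemma}
\begin{proof}
The diffeomorphism $h\mapsto h+b(\theta_j)q_j^2/2$ acts on $x_j$ by a shear. Tamarkin's Fourier transform in $q_j$ is an equivalence which rotates $x_j$ by a right angle \cite[Theorems 3.5 and 3.6]{Tam}; the other variables are passive parameters in his proof. Both operations preserve conic sheaves and commute with restriction to a value of $\theta$. Both lift to transformations preserving $dh-p\,dq-\nu\,d\theta$ and $h-q\cdot p/2$.

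A small rotation is a product of three shears, alternately horizontal and vertical. So for bounded $\Omega$, a finite composite $U$ of these operations acts by $x\mapsto e^{\ii\theta}x$. Preservation of the contact form then forces $\nu\mapsto\nu+\mu(x)$. Thus $U$ identifies the sheaves having $\nu=0$ with the movies.

The sheaves having $\nu=0$ are those pulled back from $\cC$. To see this, identify $\Omega$ with $\RR^n$. The microlocal cutoff \cite{GuS} shows that convolution with each quadrant $\{\pm\theta_j\ge0,\ h\ge0\}$ kills such a sheaf. So does convolution with each ray $\{\pm\theta_j\geq 0\}$, and this says that the sheaf is constant in $\theta_j$.

This proves the lemma for bounded $\Omega$, and we pass to the limit for the rest.
\end{proof}

Movies on $\RR^n$ are stable under colimits. By the microsupport estimate for proper pushforward, they are stable under convolution in $\theta$ with compactly supported sheaves, and hence with all sheaves. Letting $\cG\in\cA$ act by convolution with its reflection, we make $\cC$ an $\cA$-module, with
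\[
\cG*F=\pr_!(\cG\otimes\widetilde F).
\]

Fix an integer $k>2^{n+2}\max a_{ij}$ divisible by $4$. For $l\in\ZZ^n$ with $k/2\le l_j<3k/4$, put
\[
P_l=\CC_{\{h\ge\sigma(0,q)\}},\qquad\sigma(\theta,q)=\sum_j\tan(\theta_j+b_j)\frac{q_j^2}2,\qquad b_j=\begin{cases}0&q_j\ge0,\\2\pi l_j/k&q_j<0.\end{cases}
\]
Its $\ms$ is a product of bent lines, with rays at angles $0$ and $2\pi l_j/k$. As long as none of the rotated rays is vertical, its movie is $\CC_{\{h\ge\sigma(\theta,q)\}}$, since $\partial\sigma/\partial\theta_j=\mu_j$. Taking all $l_j=k/2$ gives the plane $P=\CC_{\{h\ge0\}}$.

Let $\Psi_l:\cC\to\cA$ be the right adjoint of $-*P_l$, and let $\Psi$ be that of $-*P$. For $T\subset\{1,\dots,n\}$, let $l_T$ be $l$ with the coordinates outside $T$ set to zero.

\begin{lemma}\label{lem:psi}
Let $F\in\cC$.
\begin{enumerate}
\item The functor $\Psi$ preserves colimits. If $(\theta,\mu)\in\MS(\Psi F)$, then $\mu\ge0$, and $\kappa(\theta,\mu)$ lies in $\ms(F)$ after changing the signs of some coordinates.
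\item For $\mu>0$, we have $(\theta,\mu)\in\MS(\Psi_lF)$ if and only if $\kappa(\theta+2\pi l_T/k,\mu)\in\ms(F)$ for some $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
By equivariance we may work near $\theta=0$, where
\begin{equation}\label{eq:psi}
\Psi_lF=\pr_{\theta*}\,\Gamma_{\{h\ge\sigma\}}\,\pr^!F.
\end{equation}
Push $F$ forward along the proper map $(q,h)\mapsto(\rho,h)$, where $\rho_j=q_j^2/2$. The result $F'$ is conic for the linear scaling.

For the plane $P$, formula \eqref{eq:psi} is, up to shift, the Fourier--Sato transform of $F'$ restricted to the slice $(-\tan\theta,1)$. So $\Psi$ preserves colimits. By \cite[Theorem 5.5.5]{KS}, the covector $\sum_j\rho_j\,d\tan\theta_j$ lies in $\MS(\Psi F)$ exactly when $dh-\sum_j\tan\theta_j\,d\rho_j$ lies in $\MS(F')$ over $\rho$. The estimate for proper pushforward then gives $q$ with $q_j^2/2=\rho_j$ and $(q_j(1+\ii\tan\theta_j))_j\in\ms(F)$. As $\rho_j\sec^2\theta_j=\mu_j$, this proves (1).

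For (2), note that \eqref{eq:psi} makes sense for any sheaf. If the sheaf is supported on $q_j=0$, the result is constant in $\theta_j$, so its microsupport misses $\{\mu>0\}$. We may therefore replace $F$ by the direct sum of its $*$-extensions from the $2^n$ open orthants. On the orthant where the negative coordinates are those in $T$, the previous paragraph applies with $\theta+2\pi l_T/k$ in place of $\theta$. The map $q\mapsto\rho$ is a diffeomorphism on the open orthant, so the estimate is now an equality for $\mu>0$.
\end{proof}

\begin{proposition}\label{prop:monad}
The algebra $\cB=\Psi(P)$ lies in $\cA_2$, so it is a graded dg algebra over $\CC[w_1,\dots,w_n]$. For even $M$, the functor $\Psi$ identifies $\cC_M$, linearly over $\cA_M$, with the graded modules over $S\otimes_{\CC[w]}\cB$. Moreover, $\cB$ is the $n$th tensor power of the corresponding algebra for $n=1$.
\end{proposition}
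\begin{proof}
The category $\cA$ is generated by the dualizing sheaves of bounded open boxes $B$. These are invertible, with inverses $\CC_{-\overline B}$. Since $\Psi$ preserves colimits, it is therefore $\cA$-linear. By Lemmas \ref{lem:psi}(2) and \ref{lem:dense} it is conservative. The Barr--Beck theorem \cite[Proposition 4.8.5.8]{Lur1} identifies $\cC$ with the $\cB$-modules in $\cA$.

For even $M$, the cone $L_M$ is invariant under sign changes. The same two lemmas then show that $F\in\cC_M$ if and only if $\Psi F\in\cA_M$. In particular $\cB\in\cA_2$. Since $\cO_0$ is idempotent, $\cB$-modules in $\cA_M$ are the same as modules over $\cO_0*\cB=S\otimes_{\CC[w]}\cB$.

By Lemma \ref{lem:mush}, $\cC_2$ is the derived category of vector spaces, generated by $P$. So each rotation of $P$ by an element of $\pi\ZZ^n$ is a shift of $P$. The weight spaces of $\cB$ are the morphisms from $P$ to these rotations, and are therefore one-dimensional. External product gives a map of algebras from the tensor power to $\cB$. It is an isomorphism in each weight, as it takes isomorphisms to isomorphisms.
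\end{proof}

\subsection{One variable}
Let $K_l$ be the factorization $\CC[v]\xrightarrow{v^l}\CC[v](l)\xrightarrow{v^{k-l}}\CC[v](k)$.

\begin{proposition}\label{prop:line}
For $n=1$ there is an equivalence $\cB\simeq\cE$ of graded $\CC[w]$-algebras. It can be chosen so that the resulting equivalence $\cC_k\cong D(\CC[v],v^k)$ takes each $P_l$ to $K_l$.
\end{proposition}
\begin{proof}
Represent $\cB$ by a dg algebra flat over $\CC[w]$. We have just seen that $H^*\cB=\CC[\eta^{\pm1}]$, with $\eta$ of weight $1$.

\emph{An idempotent.} By Proposition \ref{prop:monad}, $\cC_k$ consists of modules over $\CC[v]\otimes_{\CC[w]}\cB$, where $w=v^{k/2}$. The twist $(1)$ is rotation by $2\pi/k$. The space $\Hom(P,P(1))$ is spanned by $v$, so up to a scalar $v$ is the restriction map between the two constant sheaves. Its fiber is the constant sheaf on
\[
\{0\le h<\tan(2\pi/k)\,q^2/2\}.
\]
This set has two components, so the cone of $v$ is decomposable.

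The cone of $v$ is a twist of the module $\cB/w$. Its graded endomorphism complex is the sum of $\cB/w$ and a shifted copy of $(\cB/w)(1)$. Only the first summand contributes in weight zero, since $k/2>1$. Hence the weight zero part of $H^0(\cB/w)$ contains a nontrivial idempotent.

The weight zero part of $\cB/w$ is the cone of a map $\CC\eta^{-1}\to\CC$. It follows that $\eta$ has degree $-1$ and that the weight zero part of $H^*(\cB/w)$ is $\CC\times\CC$.

\emph{The algebra.} For degree reasons $w=d\alpha$, with $\alpha$ of weight $1$ and degree $-1$. For $\lambda\in\CC$, the square of $\alpha+\lambda\eta$ is closed. Its class is $[\eta]^2$ times a monic quadratic polynomial in $\lambda$. After changing $\alpha$, we may assume that this polynomial is $\lambda^2+\ell\lambda$. Then $[\alpha^2]=0$ and $[\alpha\eta+\eta\alpha]=\ell[\eta]^2$.

The weight zero part of $H^*(\cB/w)$ has basis $1$ and $e=\alpha\eta^{-1}$, and these relations give $e^2=\ell e$. So $\ell\ne0$. Put $\beta=\alpha-\ell\eta$. Then $d\beta=w$ and $[\beta^2]=0$.

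Starting from $\alpha_1=\alpha$, we solve $d\alpha_m=\sum_{i+j=m}\alpha_i\alpha_j$ inductively. The right side is a cocycle of weight $m$ and degree $2-2m$. It is exact for $m=2$ by our choice of $\alpha$. It is exact for $m>2$ because the cohomology of weight $m$ lies in degree $-m$. Do the same for $\beta$. We obtain a map to $\cB$ from the free dg algebra $\widetilde\cE=\CC[w]\langle\alpha_m,\beta_m\rangle$ with these differentials.

Modulo $w$, the algebra $\widetilde\cE$ is the standard free resolution of $\CC\langle\alpha,\beta\rangle/(\alpha^2,\beta^2)$. As the weights are bounded below, $\widetilde\cE$ is a resolution of $\CC[w]\langle\alpha,\beta\rangle/(\alpha^2,\beta^2)$. The latter has a $\CC[w]$-basis consisting of the $(\alpha-\beta)^m$ and the $\alpha(\alpha-\beta)^m$, so its cohomology is $\CC[\alpha-\beta]$. Both $\widetilde\cE\to\cB$ and $\widetilde\cE\to\cE$ act on cohomology by inverting $\alpha-\beta$. So both targets are the derived localization of $\widetilde\cE$ at this class, and $\cB\simeq\cE$.

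\emph{The bent lines.} By construction $P=P_{k/2}$ goes to $K_{k/2}$. Let $J_l$ be the kernel of the restriction $P_l\to P_{l+1}$. The explicit movies show that $J_{l+1}=J_l(1)$.

The sheaf $J_{k/2}$ is one of the two summands of the fiber of $v$. On the algebraic side these summands are shifts of the modules $\CC(1)$ and $\CC(k/2+1)$. The automorphism of $\cE$ exchanging $\alpha$ and $\beta$ exchanges $e$ and $1-e$. So we may arrange that $J_l$ goes to a shift of $\CC(l+1)$.

Suppose $P_l$ goes to $K_l$. The graded space $\Hom^*(\CC(l+1),K_l)$ is one-dimensional, spanned by the class of the extension $K_l\to K_{l+1}\to\CC(l+1)$. The map $J_l\to P_l$ is nonzero, since its cone $P_{l+1}$ is indecomposable. Hence $P_{l+1}$ goes to $K_{l+1}$.
\end{proof}

\subsection{Matching supports}
From now on $M=kA$ and $S=\CC[u_1,\dots,u_n]$. We put $z_i=u_i^k$ and $v_j=\prod_iu_i^{a_{ij}}$, so that $W_M^\vee=W^\vee$. Corollary \ref{cor:alg} and Propositions \ref{prop:monad} and \ref{prop:line} give an $\cA_{kA}$-linear equivalence
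\begin{equation}\label{eq:big}
\cC_{kA}\cong D(S,W^\vee),\qquad\cO_0*P_l\mapsto K_l=\bigotimes_j(v_j^{l_j},v_j^{k-l_j}).
\end{equation}

Let $L^r$ be the rotation of $L_A$ by $\frac{2\pi r}kA^{-1}\one$. For $\Pi\subset\{1,2\}$, put $L^\Pi=\bigcup_{r\in\Pi}L^r\subset L_{kA}$. For integer $r$, the image of $\LL_{I,m}$ lies in $L^r$ if $m_i\equiv r\pmod k$ for all $i\in I$, and it misses $L^r$ otherwise. Call $(I,m)$ \emph{extraneous} if $I$ is full and this image misses $L^\Pi$.

\begin{proposition}\label{prop:support}
Under \eqref{eq:big}, the subcategory $\cC_{L^\Pi}$ is the right orthogonal of the $N_{I,m}$ with $(I,m)$ extraneous.
\end{proposition}
\begin{proof}
Let $F$ correspond to $E$, and let $I$ be full. By Proposition \ref{prop:line} and Lemma \ref{lem:gen}, $P_l$ lies in the thick subcategory generated by the rotations of $P$ through $\frac{2\pi}k\ZZ^n$. So $\Psi_lF\in\cA_{kA}$. Up to shifts, its microstalk along $\LL_{I,m}$ is
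\[
\Hom(N_{I,m}*P_l,F)=\Hom(N_{I,m}\otimes K_l,E)=\bigoplus_T\Hom(N_{I,m+Al_T},E),
\]
because every $v_j$ kills $N_{I,m}$. By Lemma \ref{lem:psi}(2), this sum vanishes exactly when $\ms(F)$ misses the images of all the strata $\LL_{I,m+Al_T}$.

We claim that if $(I,m)$ is extraneous, we can choose $l$ so that every $(I,m+Al_T)$ is extraneous. Choose the $l_j$ in order. For each $j$ take $i\in I$ with $a_{ij}>0$, and require
\[
(m+Al_T)_i+a_{ij}l_j\not\equiv1,2\pmod k\qquad\text{for all }T\subset\{1,\dots,j-1\}.
\]
This excludes at most $2^ja_{ij}$ of the $k/4$ available values, which proves the claim.

Hence $E$ is right orthogonal to all extraneous $N_{I,m}$ if and only if $\ms(F)$ misses all extraneous strata. By Lemma \ref{lem:dense}, this means that $\ms(F)\subset L^\Pi$.
\end{proof}

\section{Proof of mirror symmetry}

It remains to apply the doubling theorem and to read off the resulting category algebraically.

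\subsection{Two copies of the skeleton}
Put $R=\CC[z_1,\dots,z_n]$ and $\bz=z_1\cdots z_n$. For a graded $S$-module $E$, let $E_r$ be its part in the class $-(r+1)\one$. This is a $\sfG_A$-graded $R$-module. Multiplication by $(u_1\cdots u_n)^{k-1}$ and by $u_1\cdots u_n$ gives $R$-linear maps
\[
a:E_1\to E_2,\qquad b:E_2\to E_1,\qquad ab=ba=\bz.
\]
Over $R$, these generate all the maps between the two classes. We call such data a \emph{pair}. Let $D_{12}$ be the coderived category of pairs of factorizations of $W^\vee$. Let $\cK$ be the kernel of the functor $D_{12}\to D(R,W^\vee)$ which takes a pair to $E_2$.

\begin{proposition}\label{prop:kernel}
The category $\cW(V)^\op$ is equivalent to the category of compact objects of $\cK$.
\end{proposition}
\begin{proof}
For $I$ full, $(I,m)$ is extraneous exactly when $N_{I,m}$ is killed by the restriction $E\mapsto(E_r)_{r\in\Pi}$. By Lemma \ref{lem:gen}, these modules generate all finitely generated factorizations whose components are killed by restriction. So by Proposition \ref{prop:support}, $\cC_{L^\Pi}$ is the Verdier quotient of $D(S,W^\vee)$ by such factorizations.

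Restriction of modules is exact. Its left adjoint, induction, is a right inverse to it. Hence, modulo the modules killed by restriction, induction is exact and the counit is invertible. It follows that restriction and induction give inverse equivalences between the Verdier quotient and the category of restricted factorizations. Thus
\[
\cC_{L^1\cup L^2}\cong D_{12},\qquad\cC_{L^2}\cong D(R,W^\vee),
\]
and the left adjoint to the inclusion $\cC_{L^2}\subset\cC_{L^1\cup L^2}$ is the functor $E\mapsto E_2$.

A nonzero point of $L^r$ has some monomial of $W$ with argument $2\pi r/k$. For $r=1,2$ this is not a multiple of $\pi/2$, so $L^r\cap\ii\RR^n=0$. We may therefore apply Lemma \ref{lem:mush} and Theorem \ref{thm:gps}. They identify the compact objects of $\cK$ with the opposite of the subcategory generated by the linking disks of $L^1$, inside the Fukaya category stopped at the links of $L^1$ and $L^2$.

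These links are the cores of two rotated copies of the hypersurface $Y$ of Proposition \ref{prop:skel}. The cones $L^r$ with $1\le r\le2$ meet only at the origin, and the rotation is positively transverse to $Y$. So after shrinking $Y$, the second copy is isotopic, in the complement of the first, to a small positive pushoff of the first. Theorem \ref{thm:double} completes the proof.
\end{proof}

\subsection{Kn\"orrer periodicity}
The next statement is a version of the theorem of \cite{Or,Hir}. We include a proof because $W^\vee$ may vanish on components of $\partial\CC^n$. Put $\bar R=R/(\bz)$.

\begin{proposition}\label{prop:knorrer}
There are equivalences $D(\bar R,W^\vee)\cong\cK\cong D(R[z_0],W^\vee+z_0\bz)$.
\end{proposition}
\begin{proof}
Consider the three functors
\[
D(\bar R,W^\vee)\xrightarrow{\ \iota\ }\cK\xrightarrow{\ \Xi\ }D(R[z_0],W^\vee+z_0\bz)\xrightarrow{\ \Theta\ }D(\bar R,W^\vee).
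\]
The first takes $E$ to the pair $(E,0)$. The second takes a pair to $E_1[z_0][1]\oplus E_2[z_0]$, with $a+z_0b$ added to the differential. The third is derived reduction modulo $\bz$; it is ordinary reduction on factorizations without $\bz$-torsion. The isomorphisms below hold up to fixed shifts and twists.

First, $\Xi\iota\Theta\cong\mathrm{id}$. Let $E$ have free components, and let $z_0'$ be a new variable. Tensor $E[z_0']$ with the rank one factorization $(\bz,z_0'-z_0)$. The result maps naturally onto $(E/\bz E)[z_0']=\Xi\iota\Theta E$, and also onto $E[z_0']/(z_0'-z_0)=E$. Both maps have contractible kernel.

Next, let $E$ be any pair without $\bz$-torsion. Then $\Theta\Xi E$ is the direct-sum totalization of
\[
E_1/\bz\xrightarrow{\ a\ }E_2/\bz\xrightarrow{\ b\ }E_1/\bz\xrightarrow{\ a\ }\cdots.
\]
This sequence is exact except at its first term, where the kernel is $bE_2/\bz E_1\cong\coker a$. So $\Theta\Xi E\cong\coker a$. Every factorization over $\bar R$ is such a cokernel: take $E_2$ to be a free cover over $R$, and $E_1$ the kernel. Hence $\Theta$ is essentially surjective.

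Finally, an object of $\cK$ is represented by a pair without $\bz$-torsion, since projective pairs have none. For such a pair there is an exact sequence
\[
0\to(E_1,E_2)\to(E_2,E_2)\to\iota(\coker a)\to0,
\]
where the middle pair has maps $1$ and $\bz$. The middle pair is zero in $D_{12}$, because $E_2$ is zero in $D(R,W^\vee)$. So $\iota$ is essentially surjective too.

Thus $\Xi$ and $\Xi\iota$ have essentially surjective right inverses, namely $\iota\Theta$ and $\Theta$. Each is therefore full, conservative and essentially surjective. A full conservative exact functor is faithful, so both are equivalences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:kernel} and \ref{prop:knorrer},
\[
\cW(V)^\op\cong\MF^{\Gamma^\vee}(\CC^{n+1},z_0\bz+W^\vee)\cong\MF^{\Gamma^\vee}(\partial\CC^n,W^\vee).
\]
The middle category is equivalent to its opposite: dualize a matrix factorization and change the sign of one differential. This proves the graded statement. The 2-periodic one follows by Appendix \ref{sec:app}.
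\end{proof}

\begin{remark}
The case $\Pi=\{2\}$ of the argument gives $\cW(\CC^n,\Lambda_A)\cong\MF^{\Gamma^\vee}(\CC^n,W^\vee)$. This is Berglund--H\"ubsch mirror symmetry for the Landau--Ginzburg model, with its stop taken to be the tailored fiber $Y$.
\end{remark}

\appendix
\section{Gradings and 2-periodicity}\label{sec:app}

In Theorem \ref{thm:double}, the hypersurface $Y$ inherits its grading and orientation data from $\CC^n$, through the trivialization of its symplectic normal bundle by $Z$. Since $ZW_2>0$ along the core, this is homotopic to the trivialization by $dW_2$. The family $dW_s$ connects that to $dW$. So $V$ is graded by the residue of $dx_1\cdots dx_n/(W-1)$, and its background class is zero. Modulo $2$ this is the grading by orientations. As cocores generate and can be graded, the 2-periodic category of $V$ is the 2-periodization of the graded one.

On the mirror, $\delta$ has infinite order in $\sfG_A$. For graded matrix factorizations $E,E'$ we therefore have
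\[
\Hom_{G^\vee}(E,E')=\bigoplus_{m\in\ZZ}\Hom_{\Gamma^\vee}(E,E'(m\delta))=\bigoplus_{m\in\ZZ}\Hom_{\Gamma^\vee}(E,E'[2m]).
\]
So the 2-periodization of $\MF^{\Gamma^\vee}$ embeds fully faithfully in $\MF^{G^\vee}$.

The polynomial $z_0\bz+W^\vee$ is itself invertible, in $n+1$ variables, and the proof of Lemma \ref{lem:gen} applies unchanged to the grading by $\sfG_A/\delta$. Hence $\MF^{G^\vee}$ is generated by twists of structure sheaves of coordinate subspaces. These lift to $\MF^{\Gamma^\vee}$, so the embedding is an equivalence. The proof of Proposition \ref{prop:knorrer} also applies unchanged to this grading. We conclude that, as 2-periodic categories,
\[
\cW(V)\cong\MF^{G^\vee}(\CC^{n+1},z_0z_1\cdots z_n+W^\vee)\cong\MF^{G^\vee}(\partial\CC^n,W^\vee).
\]

\end{document}
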